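# Singular sets and blow-up limits of anisotropic minimal partitions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine how large the singular set of a minimal partition of $\mathbb R^n$ can be when each pair of phases has its own smooth elliptic surface tension. A compact set is contained in such a singular set if and only if its Assouad dimension is less than $n-1$. Moreover, each such set is exactly the set of points at which some minimal partition has no conical blow-up limit. In particular, minimal networks in the plane can have Cantor sets of singularities, and minimal interfaces in $\mathbb R^3$ can have singular sets of dimension arbitrarily close to $2$. The key idea is that a Whitney triangulation, coloured with finitely many phases, admits a paired calibration.

## 1. Introduction

Much of what is known about the singularities of a solution $E$ of a Plateau problem is read from its blow-up limits, the limits of
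$$r^{-1}(E-x),\qquad r\to0. \tag{1.1}$$
Two facts make this possible: the limits are again minimal, and they are cones. For Almgren minimal sets see David [10]. For the topological minimal sets of [18], both facts were established by Liang [19]. Dimension reduction then shows that the singular set has codimension at least one in $E$. In $\mathbb R^3$ the list of cones leads to Taylor's theorem [27], and to the classification of entire minimal sets, begun in [10] and recently completed by Caselli and Lihn [9].

In codimension one, the topological constraint says that a competitor separates what $E$ separates. So one really minimizes the area of the interfaces of a partition. Since Almgren's memoir [2], such problems have also been studied for energies that depend on the direction of an interface and on the two phases that it separates, as for grain boundaries in a polycrystal. The monotonicity formula is then unavailable, and with it the proof that blow-up limits are cones. The question is how much of the structure of the singular set survives.

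In this article we answer this question for the following class of energies.

**Definition 1.2.** Let $\varphi_{ij}=\varphi_{ji}$, $1\le i\ne j\le N$, be norms on $\mathbb R^n$, called tensions. A partition of an open set $U$ is a function $u\in BV_{loc}(U;\{1,\dots,N\})$. Its energy in a Borel set $A$ is
$$\Phi(u;A)=\int_{J_u\cap A}\varphi_{u^-u^+}(\mu)\,d\mathcal H^{n-1},$$
where $J_u$ is the jump set, $u^\pm$ are the traces, and $\mu$ is the unit normal pointing to the side of $u^+$. We say that $u$ is *minimal* in $U$ if $\Phi(u;W)\le\Phi(w;W)$ whenever $W$ is open and $\{u\neq w\}\Subset W\Subset U$.

We only consider *elliptic* systems of tensions (Definition 2.3). This means that the norms are smooth and uniformly convex, and that flat interfaces are strictly minimizing in Almgren's sense. A point of the closed interface is *regular* if near it there are only two phases, separated by a smooth hypersurface. The other points of the interface form the closed set $\operatorname{Sing}u$.

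The following is known.

- For $N=2$, Almgren, Schoen and Simon [3] proved that $\mathcal H^{n-3}(\operatorname{Sing}u)=0$.
- For immiscible fluids, where $\varphi_{ij}=\sigma_{ij}|\cdot|$ and the weights satisfy strict triangle inequalities, blow-up limits are cones and $\operatorname{Sing}u$ has dimension at most $n-2$. See White [28], Leonardi [17] and Morgan [22].
- For multiples of a single norm, under a condition on the weights, Almgren [2] proved that $\mathcal H^{n-1}(\operatorname{Sing}u)=0$. Planar clusters with one common smooth, uniformly convex tension have finitely many junctions [23, 13].
- For general tensions, Ambrosio and Braides [4] developed the theory of lower semicontinuity and existence.

We know of no earlier elliptic example whose singular set has dimension larger than $n-2$. Our main theorem is the following.

**Theorem 1.3.** *Let $n\ge2$, and let $S\subset\mathbb R^n$ be compact and nonempty. The following are equivalent.*

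*$1^\circ$ The Assouad dimension of $S$ is less than $n-1$.*

*$2^\circ$ For some elliptic system of tensions, there is a minimal partition $u$ of a neighborhood of $S$ such that $S\subset\operatorname{Sing}u$.*

*$3^\circ$ For some elliptic system of tensions that satisfies the strict triangle inequalities, there is a minimal partition of $\mathbb R^n$ which is locally polyhedral outside $S$, and none of whose blow-up limits at points of $S$ is a cone.*

For instance, $S$ can be the middle-third Cantor set in $\mathbb R^2$, or the von Koch curve in $\mathbb R^3$. Bounding the number of phases does not improve the dimension.

**Theorem 1.4.** *There is an absolute constant $N_0$ with the following property. For each $n\ge2$ and each $s\in(n-2,n-1)$, some elliptic system with at most $N_0$ phases has a minimal partition of $\mathbb R^n$ whose singular set has Hausdorff dimension $s$.*

The examples use tensions that are not proportional to each other. They say nothing new about minimizers of the Hausdorff measure; see Section 6.3.

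Here is the idea of the proof. We triangulate $\mathbb R^n\setminus S$ by Whitney simplices. Condition $1^\circ$ gives a bounded flow that leaves each simplex at a rate proportional to its perimeter. From it we get a bounded vector field, constant on each simplex, whose normal component jumps by $1$ across every facet. A finite colouring of the vertices turns the triangulation into a partition, and the field into a paired calibration in the sense of Brakke [8] and Lawlor–Morgan [16]. This is Section 3.

The main difficulty is to find *elliptic* tensions for which this calibration is exact. We add to the area a large penalty, built from the gradients of the hat functions of the triangulation. The penalty vanishes on our interfaces, and it cannot destroy ellipticity. We then round off its corners with the slope that the calibration requires. This is Section 4. In Section 5 we prove the converse, through an $\varepsilon$-regularity theorem for arbitrary elliptic systems.

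Choosing the minimizer first and the integrand afterwards is a classical strategy for vector-valued variational integrals; see Mooney–Savin [21] and Guerra–Tione [14]. Section 5 follows the usual scheme of excess decay [25, 7, 12]. The passage from $\varepsilon$-regularity to porosity is as in Rigot [24] and Kristensen–Mingione [15]; see also [11].

## 2. Preliminaries

### 2.1 Basic notation

We set $d=n-1$. We write $|A|$ for Lebesgue measure, except that $|F|$ and $|\partial T|$ denote the $\mathcal H^d$ measure of a facet and of the boundary of a simplex. Integrals over jump sets are taken with respect to $\mathcal H^d$. We refer to [5] for the standard theory of $BV$ functions.

The Assouad dimension $\dim_AS$ is the infimum of those $s$ for which there is $C$ such that, for $0<\rho<R$, each set $S\cap B(x,R)$ can be covered by $C(R/\rho)^s$ balls of radius $\rho$. It is at least the Hausdorff dimension.

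The closed interface $E_u$ is the support of $\mathcal H^d\llcorner J_u$. A blow-up limit of $u$ at $x$ is an $L^1_{loc}$ limit of $u(x+r_m\,\cdot)$ with $r_m\to0$. A partition is a cone if it is invariant under all positive dilations.

For a function $f$ on the set of phases, put $[f]=f(u^+)-f(u^-)$. Then $D(f\circ u)=[f]\,\mu\,\mathcal H^d\llcorner J_u$. Hence, for any vectors $v_1,\dots,v_N\in\mathbb R^n$,
$$\int_{J_u\cap W}[v]\cdot\mu=\int_{J_w\cap W}[v]\cdot\mu\qquad\text{if }\{u\ne w\}\Subset W\Subset U. \tag{2.1}$$

### 2.2 Elliptic tensions

Given phases $i\ne j$ and a unit vector $\nu$, the flat partition $h_{ij,\nu}$ equals $j$ where $x\cdot\nu>0$, and $i$ elsewhere. Put $f(i)=0$, $f(j)=1$, and $f(k)=\frac12$ for the other phases. On the jump set of any partition, define
$$e_\nu=1-[f]\,\mu\cdot\nu\in[0,2]. \tag{2.2}$$
On an interface oriented from $i$ to $j$ we have $e_\nu=\frac12|\mu-\nu|^2$. On an interface between any other pair of phases, $e_\nu\ge\frac12$.

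**Definition 2.3.** The system $(\varphi_{ij})$ is *elliptic* if the following hold.

$1^\circ$ Each $\varphi_{ij}$ is $C^\infty$ away from $0$, and $D^2\varphi_{ij}(\nu)$ is positive definite on $\nu^\perp$.

$2^\circ$ There is $c>0$ such that, for each $h=h_{ij,\nu}$, each ball $B$ and each partition $w$ with $\{w\ne h\}\Subset B$,
$$\Phi(w;B)-\Phi(h;B)\ge c\big(\mathcal H^d(J_w\cap B)-\mathcal H^d(J_h\cap B)\big)=c\int_{J_w\cap B}e_\nu .$$

The last equality follows from (2.1). We will check ellipticity by the following criterion.

**Lemma 2.4.** *Assume $1^\circ$ of Definition 2.3, and let $c_0>0$. Suppose that for all $i\neq j$ and all unit vectors $\nu$, there are vectors $v_1,\dots,v_N$ with $v_j-v_i=D\varphi_{ij}(\nu)$ and*
$$(v_l-v_k)\cdot\mu\le\varphi_{kl}(\mu)-c_0|\mu|\qquad\text{for all }\mu,\ k\ne l,\ \{k,l\}\ne\{i,j\}.$$
*Then the system is elliptic, and $\varphi_{ij}(\nu)\le\varphi_{ik}(\nu)+\varphi_{kj}(\nu)-2c_0$ for distinct $i,j,k$.*

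Proof. Uniform convexity gives $\varphi_{ij}(\mu)-D\varphi_{ij}(\nu)\cdot\mu\ge c|\mu-\nu|^2$ for unit vectors $\mu$. So $\varphi_{w^-w^+}(\mu)-[v]\cdot\mu\ge c\,e_\nu$ on every jump set, and the left side vanishes for $w=h_{ij,\nu}$. Integrate and use (2.1). For the last claim, write $\varphi_{ij}(\nu)=(v_j-v_k)\cdot\nu+(v_k-v_i)\cdot\nu$. ∎

For example, let $\varphi_{ij}=\sigma_{ij}\varphi$, where $\varphi$ satisfies $1^\circ$ and the weights satisfy strict triangle inequalities. This system is elliptic: take $v_k=\frac12(\sigma_{ik}-\sigma_{jk})D\varphi(\nu)$, with $\sigma_{kk}=0$.

### 2.3 Two known results

**Theorem 2.5** (Two phases; see [1, 25, 7]). *Let $u$ be minimal for an elliptic system, and suppose that it takes only the values $i$ and $j$. Let $x\in E_u$. If $r_m^{-d}\int_{J_u\cap B(x,r_m)}e_{\nu_m}\to0$ for some $r_m\to0$ and some unit vectors $\nu_m$, then $x$ is regular.*

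**Theorem 2.6** (Meyers–Ziemer [20]). *Let $\omega\ge0$ be a measurable function with $\int_{B(x,R)}\omega\le C_0R^{n-1}$ for all balls. Then $\int|g|\,\omega\le C(n)\,C_0\,|Dg|(\mathbb R^n)$ for all compactly supported $g\in BV(\mathbb R^n)$.*

### 2.4 A triangulation by dyadic cubes

In a triangulation, we call the $n$-simplices *cells* and the $d$-simplices *facets*. The next construction is standard.

**Lemma 2.7.** *Let $S$ be compact and nonempty. Then $\mathbb R^n\setminus S$ has a locally finite triangulation with a bounded number of cells at each vertex, such that:*

- *$\operatorname{diam}T$ is comparable to $\operatorname{dist}(x,S)$ for every cell $T$ and every $x\in T$;*
- *each cell is the image of one of finitely many simplices by a map $x\mapsto a+2^mx$, $m\in\mathbb Z$.*

Proof. Take the closed dyadic Whitney cubes of $\mathbb R^n\setminus S$ [26, Chapter VI]. The sides of two touching cubes have ratio at most $4$. Call a $k$-face of a Whitney cube *minimal* if it contains no $k$-face of a Whitney cube as a proper subset.

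Suppose that a smaller cube $Q'$ meets the relative interior of a $k$-face $F$ of $Q$, with $k\ge1$. Then $Q'\cap F$ is a $k$-face of $Q'$. The dyadic ancestor of $Q'$ with the size of $Q$ has $F$ as a face, and near $F$ it is filled by smaller Whitney cubes. So $F$ is tiled by smaller $k$-faces.

It follows that each point lies in the relative interior of exactly one minimal face, which is a face of a smallest cube containing that point. It also follows that the boundary of a minimal face is a finite union of minimal faces. Thus the minimal faces form a complex of convex cells, and we take its barycentric subdivision. In a cube of side $\ell$, all vertices belong to $\frac\ell8\mathbb Z^n$. This gives all the stated properties. ∎

## 3. The construction of the partition

Let $\nu_{T,F}$ be the outer unit normal of the cell $T$ along its facet $F$.

**Definition 3.1.** Let $S\subset\mathbb R^n$ be closed, with $|S|=0$. A locally finite triangulation of $\mathbb R^n\setminus S$ is *admissible* if the following hold.

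$1^\circ$ The number of cells at a vertex is bounded. Moreover, there are numbers $r(z)>0$, indexed by the vertices, such that the vectors $\nabla\psi_z|_T$ form a finite set. Here $\psi_z$ is the piecewise affine function equal to $r(z)$ at $z$ and to $0$ at the other vertices.

$2^\circ$ $\sum_F\mathcal H^d(F\cap B)<\infty$ for each ball $B\subset\mathbb R^n$.

$3^\circ$ There is a bounded family of vectors $q_F$, each normal to its facet $F$, such that for each cell $T$,
$$\sum_{F\subset T}|F|\,q_F\cdot\nu_{T,F}=\tfrac12|\partial T|. \tag{3.2}$$

**Lemma 3.3.** *If $S$ is compact and $\dim_AS<d$, then the triangulation of Lemma 2.7 is admissible.*

Proof. For $1^\circ$, let $r(z)$ be the largest power of $2$ not exceeding $\operatorname{dist}(z,S)$.

Put $\omega=1/\operatorname{dist}(\cdot,S)$. We claim that
$$\int_{B(x,R)}\omega\le CR^{d}\qquad\text{for all }x,R. \tag{3.4}$$
This is clear if $\operatorname{dist}(x,S)\ge2R$. Otherwise $\operatorname{dist}(\cdot,S)\le3R$ on the ball. Fix $s$ with $\dim_AS<s<d$. For $\rho\le 3R$, the part of the ball within distance $\rho$ of $S$ has volume at most $C(R/\rho)^s\rho^n$. Summing over dyadic values of $\rho$ bounds the integral by $C\sum_\rho R^s\rho^{d-s}\le CR^d$.

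Since $|\partial T|\le C\int_T\omega$, condition $2^\circ$ follows from (3.4).

For $3^\circ$, let $g=\sum g_T1_T$ be a finite sum. Name the two cells at each facet $T_F$ and $T'_F$. By (3.4) and Theorem 2.6,
$$\Big|\sum_T\tfrac12|\partial T|\,g_T\Big|\le C\int|g|\,\omega\le C\sum_F|F|\,|g_{T_F}-g_{T'_F}|.$$
By the Hahn–Banach theorem, there are bounded numbers $\lambda_F$ such that for all such $g$,
$$\sum_T\tfrac12|\partial T|\,g_T=\sum_F|F|\,\lambda_F\,(g_{T_F}-g_{T'_F}).$$
Set $q_F=\lambda_F\,\nu_{T_F,F}$, and take $g=1_T$ to get (3.2). ∎

In the rest of this section and in Section 4, we fix an admissible triangulation and set $\delta=1/12$.

**The colours.** Divide the bounded set $\{q_F\}$ into finitely many classes of diameter at most $\delta$. The vertices have bounded degree, so there is a finite colouring $\kappa_0$ of the vertices which gives different colours to distinct vertices at graph distance at most $2$. A simplex that contains a given vertex $z$ is then determined by its set of $\kappa_0$-colours.

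The final colour $\kappa(z)$ consists of the following data:

- the colour $\kappa_0(z)$;
- the pairs $(\kappa_0(T),\nabla\psi_z|_T)$, for the cells $T\ni z$;
- the pairs $(\kappa_0(F),\text{ class of }q_F)$, for the facets $F\ni z$.

Here $\kappa_0(T)$ denotes the set of colours of the vertices of $T$, and similarly for facets and for $\kappa$. There are finitely many final colours. By construction,
$$\kappa(F)=\kappa(F')\ \Longrightarrow\ |q_F-q_{F'}|\le\delta. \tag{3.5}$$

**The partition.** The phases are the sets $\kappa(T)$, numbered from $1$ to $N$. Each consists of $n+1$ colours. Define $u=\kappa(T)$ on $T$.

Two cells with a common facet have different phases, because their two remaining vertices are at graph distance at most $2$. By $2^\circ$, the function $u$ belongs to $BV_{loc}(\mathbb R^n)$, and $J_u$ is the union of the facets up to an $\mathcal H^d$-null set. We call two phases *neighbors* if they occur in two cells with a common facet.

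**A matrix and a vector for each phase.** Let $\Psi$ be the map with one component for each colour $a$, namely $\Psi_a=\sum_{\kappa(z)=a}\psi_z$. It is continuous and piecewise affine on $\mathbb R^n\setminus S$. By the definition of $\kappa$, the matrix $D\Psi|_T$ depends only on the phase $k$ of $T$. Call it $G_k$.

The nonzero rows of $G_k$ are those indexed by the colours of $k$. The row of $\kappa(z)$ is an inner normal to the facet of $T$ opposite to $z$. In particular, any two nonzero rows are linearly independent.

Choose one cell $T_k$ of each phase $k$, and define $y_k\in\mathbb R^n$ by
$$y_k\cdot\nu_{T_k,F}=q_F\cdot\nu_{T_k,F}-\tfrac12\qquad\text{for all facets }F\subset T_k. \tag{3.6}$$
The only linear relation between the $n+1$ normals is $\sum|F|\,\nu_{T_k,F}=0$. So (3.2) is exactly the condition for (3.6) to be solvable.

**Lemma 3.7.** *Let $k\ne l$. Then $G_k\ne G_l$, and the following hold.*

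*$1^\circ$ If all rows of $G_l-G_k$ are multiples of a unit vector $\nu$, then $|(y_l-y_k)\cdot\nu|\le1+\delta$.*

*$2^\circ$ If $k$ and $l$ are neighbors, then all facets between them have the same unit normal $\nu_{kl}$, oriented from $k$ to $l$. The rows of $G_l-G_k$ are multiples of $\nu_{kl}$, and $|(y_l-y_k)\cdot\nu_{kl}-1|\le\delta$.*

Proof. Some colour of $k$ does not belong to $l$, and the corresponding row of $G_l-G_k$ is nonzero.

In case $1^\circ$, each such colour gives a row of $G_k$ parallel to $\nu$, so there is exactly one. The same holds with $k$ and $l$ exchanged. Let $F_k\subset T_k$ and $F_l\subset T_l$ be the facets that carry the $n$ common colours. Both are normal to $\nu$, and $|q_{F_k}-q_{F_l}|\le\delta$ by (3.5). Now $1^\circ$ follows from (3.6).

In case $2^\circ$, let $\nu$ be the normal of a facet between the two phases, oriented from $k$ to $l$. Since $\Psi$ is continuous across this facet, the rows of $G_l-G_k$ are multiples of $\nu$. The vector $\nu$ is a negative multiple of the row of $G_k$ whose colour is not in $l$. So it depends only on $k$ and $l$, and it is the outer normal of $T_k$ along $F_k$. Likewise, $-\nu$ is the outer normal of $T_l$ along $F_l$. By (3.6),
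$$(y_l-y_k)\cdot\nu=(q_{F_l}-q_{F_k})\cdot\nu+1. \qquad ∎$$

## 4. $u$ is minimal for an elliptic system of tensions

**Lemma 4.1.** *There is an elliptic system, satisfying the strict triangle inequalities, such that*
$$\varphi_{kl}(\mu)\ge(y_l-y_k)\cdot\mu\qquad\text{for all }k\neq l\text{ and all }\mu, \tag{4.2}$$
*with equality when $k$ and $l$ are neighbors and $\mu=\nu_{kl}$.*

Proof. For a matrix $G$ with rows $g_a$, let $G\wedge\mu$ be the family of $2$-vectors $g_a\wedge\mu$. Set
$$\varphi^0_{kl}(\mu)=|\mu|+M\,|(G_l-G_k)\wedge\mu|,$$
where the norms are Euclidean and $M$ is a large constant, the same for all pairs. For each unordered pair we construct a norm $\varphi_{kl}$ which satisfies (4.2), with the required equality, and
$$|\varphi_{kl}(\mu)-\varphi^0_{kl}(\mu)|\le2\delta|\mu|. \tag{4.3}$$
Each $\varphi_{kl}$ will be a sum of two norms given by scalar products. So it will satisfy $1^\circ$ of Definition 2.3.

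*Pairs for which $G_l-G_k$ has rank at least $2$.* Here $(G_l-G_k)\wedge\mu\ne0$ for $\mu\ne0$. We take $\varphi_{kl}=\varphi^0_{kl}$, and (4.2) holds when $M$ is large.

*Pairs of rank $1$.* Let the rows be multiples of the unit vector $\nu$, with $\nu=\nu_{kl}$ for neighbors. Write
$$\mu=\mu_\nu\nu+\mu',\qquad y_l-y_k=\sigma\nu+t,\qquad\mu',t\perp\nu.$$
Then $\varphi^0_{kl}(\mu)=|\mu|+m|\mu'|$, where $m=M|G_l-G_k|$. Fix $M$ so large that also $m>|t|$ for all these pairs. Let $\varepsilon>0$ be small.

If $k$ and $l$ are not neighbors, take
$$\varphi_{kl}(\mu)=(1+\delta)|\mu|+m\big(|\mu'|^2+\varepsilon^2\mu_\nu^2\big)^{1/2}.$$
Lemma 3.7 gives $|\sigma|\le1+\delta$, and (4.2) follows.

If they are neighbors, put $b=t/\sqrt{m^2-|t|^2}$, and take
$$\varphi_{kl}(\mu)=\Big(\sigma-m\varepsilon\sqrt{1+|b|^2}\Big)|\mu|+m\big(|\mu'+\varepsilon\mu_\nu b|^2+\varepsilon^2\mu_\nu^2\big)^{1/2}.$$
Here $|\sigma-1|\le\delta$, so the first coefficient is positive for small $\varepsilon$. We have $\varphi_{kl}(\nu)=\sigma$, and the component of $D\varphi_{kl}(\nu)$ in $\nu^\perp$ is $mb/\sqrt{1+|b|^2}=t$. Hence $D\varphi_{kl}(\nu)=y_l-y_k$. Convexity gives (4.2), with equality at $\nu$.

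In both cases (4.3) holds when $\varepsilon$ is small.

*Ellipticity.* Fix $i\ne j$ and a unit vector $\nu$, and let $p=D\varphi_{ij}(\nu)$. By (4.3),
$$p\cdot\mu\le(1+2\delta)|\mu|+M|(G_j-G_i)\wedge\mu|\qquad\text{for all }\mu.$$
The right side is the support function of the sum of two compact convex sets, so $p$ belongs to this sum. That is,
$$p\cdot\mu=p_1\cdot\mu+\langle\zeta,(G_j-G_i)\wedge\mu\rangle,\qquad |p_1|\le1+2\delta,\quad|\zeta|\le M.$$
With $f$ as in (2.2), define $v_k$ by
$$v_k\cdot\mu=f(k)\,p_1\cdot\mu+\langle\zeta,G_k\wedge\mu\rangle.$$
Then $v_j-v_i=p$. For any other pair we have $|f(l)-f(k)|\le\frac12$. Hence, by (4.3),
$$(v_l-v_k)\cdot\mu\le\varphi^0_{kl}(\mu)-(\tfrac12-\delta)|\mu|\le\varphi_{kl}(\mu)-\tfrac14|\mu|.$$
Lemma 2.4 completes the proof. ∎

**Proposition 4.4.** *For these tensions, $u$ is minimal in $\mathbb R^n$.*

Proof. Let $\{u\ne w\}\Subset W$, with $W$ open and bounded. By (4.2), (2.1), and the equality case of (4.2),
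$$\Phi(w;W)\ge\int_{J_w\cap W}[y]\cdot\mu=\int_{J_u\cap W}[y]\cdot\mu=\Phi(u;W).\qquad ∎$$

**Proof of $1^\circ\Rightarrow3^\circ\Rightarrow2^\circ$ in Theorem 1.3.** Assume $1^\circ$. Lemma 3.3 and Proposition 4.4 give a minimal partition $u$ which is locally polyhedral outside $S$.

Let $x\in S$, and let $u_\infty$ be a limit of $u(x+r_m\,\cdot)$. By (3.4), the ball $B(x,r_m)$ contains a point whose distance to $S$ lies between $cr_m$ and $r_m$. A cell containing this point and its $n+1$ adjacent cells have diameters comparable to $r_m$. Along a subsequence, their phases are fixed, and their rescaled images converge to nondegenerate simplices. So $J_{u_\infty}$ contains, up to a null set, all the facets of a nondegenerate simplex.

If $u_\infty$ were a cone, we would have $z\cdot\mu(z)=0$ for $\mathcal H^d$-almost every $z\in J_{u_\infty}$. The hyperplanes of all $n+1$ facets would then pass through the origin, which is impossible. This proves $3^\circ$.

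Finally, $3^\circ$ implies $2^\circ$, since the blow-up limit is a cone at regular points and at points outside $E_u$. ∎

## 5. The singular set of an arbitrary minimal partition

In this section we fix any elliptic system. Constants depend only on this system and on $n$. We prove the following theorem, which gives $2^\circ\Rightarrow1^\circ$ in Theorem 1.3.

**Theorem 5.1.** *There is $\alpha>0$ such that, for each minimal partition $u$, each compact subset of $\operatorname{Sing}u$ has Assouad dimension at most $d-\alpha$.*

We begin with the usual density estimates.

**Lemma 5.2.** *Let $u$ be minimal in $B=B(x,r)$. Then $\mathcal H^d(J_u\cap B)\le Cr^d$. If $|B\cap\{u\ne k\}|\le cr^n$, then $u=k$ almost everywhere in $B(x,r/2)$. If $x\in E_u$, then $\mathcal H^d(J_u\cap B)\ge cr^d$.*

Proof. Let $m(\rho)=|B(x,\rho)\cap\{u\ne k\}|$. Replacing $u$ by $k$ in $B(x,\rho)$ gives $\mathcal H^d(J_u\cap B(x,\rho))\le Cm'(\rho)$ for almost every $\rho$. This proves the upper bound.

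The isoperimetric inequality then gives $m^{d/n}\le Cm'$. So $m(r/2)>0$ implies $m(r)>cr^n$. The last claim follows by applying the relative isoperimetric inequality to the phase of largest volume. ∎

We use this lemma in two ways. Sequences of minimal partitions are precompact in $L^1_{loc}$. Also, a minimal partition which is close to a flat one in $L^1$ agrees with it, in a smaller ball, outside a thin slab.

In the next two lemmas the pair $(i,j)$ is fixed.

**Lemma 5.3.** *Let $u$ be minimal in $B(0,4r)$. Suppose that $u=j$ where $x\cdot\nu>r/2$, and $u=i$ where $x\cdot\nu<-r/2$. Then*
$$\int_{J_u\cap B(0,r)}e_\nu\le\frac C{r^2}\int_{J_u\cap B(0,4r)}(x\cdot\nu)^2 .$$

Proof. Take $r=1$, and use coordinates $x=(x',x_n)$ in which $\nu$ is the last basis vector. Let $H$ be the integral on the right. Put $Z_s=\{|x'|<s\}$, and extend $u$ to $Z_2$ by $j$ above the slab and by $i$ below it. Let $h=h_{ij,\nu}$ and $p=D\varphi_{ij}(\nu)$, and set
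$$X(s)=\int_{J_u\cap Z_s}e_\nu,\qquad\Lambda(w;A)=\int_{J_w\cap A}\big(\varphi_{w^-w^+}(\mu)-[f]\,p\cdot\mu\big).$$
By (2.1), $\Lambda$ and $\Phi$ change by the same amount under compactly supported modifications. Also $\Lambda(h;\cdot)=0$.

Let $1\le s<t<2$ be such that $J_u$ has no measure on $\partial Z_s\cup\partial Z_t$. Choose a smooth function $\eta(x')$ with $|\nabla\eta|\le C/(t-s)$, which equals $0$ for $|x'|\le s$, equals $1$ for $|x'|\ge t$, and lies strictly between $0$ and $1$ elsewhere. For $a\in\{1,\eta,1-\eta\}$, put
$$u_a(x)=u\big(x',x_n/a(x')\big)\ \text{ where }a>0,\qquad u_a=h\ \text{ where }a=0.$$
The traces on the two cylinders match, so no jump is created there. Between the cylinders, the map $(x',x_n)\mapsto(x',ax_n)$ sends the oriented area element $\mu\,d\mathcal H^d$ to $\mu_a\,d\mathcal H^d$, where
$$\mu_a=(a\mu'-x_n\mu_n\nabla a,\ \mu_n).$$
We claim that on $J_u$,
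$$\big|\varphi_{u^-u^+}(\mu_a)-[f]\,p\cdot\mu_a\big|\le C\big(e_\nu+x_n^2|\nabla a|^2\big). \tag{5.4}$$
Where $e_\nu\ge\frac12$, it suffices to bound the left side by $C(1+|x_n||\nabla a|)$. Where $e_\nu<\frac12$, we are on an interface from $i$ to $j$ with $\mu_n>\frac12$. There the left side is at most $C|\mu_a'|^2$ by Taylor's formula, and $|\mu'|^2\le2e_\nu$. This proves (5.4).

Put $R=X(t)-X(s)+(t-s)^{-2}H$. By (5.4), $|\Lambda(u_a;Z_t\setminus Z_s)|\le CR$ for all three choices of $a$.

The partition $u_\eta$ is a competitor for $u$, and it equals $h$ in $Z_s$. So minimality gives $\Lambda(u;Z_s)\le CR$. The partition $u_{1-\eta}$ equals $u$ in $Z_s$, and equals $h$ outside a compact set. So ellipticity gives $cX(s)\le\Lambda(u;Z_s)+CR$.

Together these give $X(s)\le CR$, that is,
$$X(s)\le\beta X(t)+(t-s)^{-2}H,\qquad\beta=\frac C{C+1}<1.$$
Choose $\lambda<1$ with $\lambda^2>\beta$. Iterate the inequality along increasing radii $t_m\in(1,2)$ with $t_{m+1}-t_m\ge c\lambda^m$, avoiding the countably many excluded values. Since $X$ is bounded, we get $X(1)\le CH$. ∎

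Set
$$\mathcal E_u(x,r)=\min_{|\nu|=1}\ r^{-d}\int_{J_u\cap B(x,r)}e_\nu.$$

**Lemma 5.5.** *There are $\theta\in(0,1)$ and $\varepsilon_0>0$ with the following property. If $u$ is minimal in $B(x,r)$, $x\in E_u$, and $\mathcal E_u(x,r)\le\varepsilon_0$, then $\mathcal E_u(x,\theta r)\le\frac12\mathcal E_u(x,r)$.*

Proof. Let $\theta\le1/400$ be a constant to be chosen; the constants below do not depend on it. Suppose that the conclusion fails for a sequence $u_m$, with $x=0$, $r=1$ and $0<\varepsilon_m=\mathcal E_{u_m}(0,1)\to0$. Rotate so that the optimal $\nu$ is the last basis vector. Along a subsequence, the rotated tensions converge smoothly away from $0$, and $u_m\to u_\infty$ in $L^1$.

*Step 1: the limit is flat.* By Lemma 5.2, $u_\infty$ is not constant in any ball centered at $0$. Each phase other than $i$ and $j$ has perimeter at most $2\varepsilon_m$, so it is absent from $u_\infty$.

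The nonnegative measure $|D(f\circ u_m)|-D_n(f\circ u_m)$ has mass at most $\varepsilon_m$. So $f\circ u_\infty$ is a nondecreasing function of $x_n$, and hence $u_\infty=h_{ij,\nu}$. By Lemma 5.2, there are $\eta_m\to0$ such that $u_m=h_{ij,\nu}$ in $B(0,\frac12)\cap\{|x_n|>\eta_m\}$.

*Step 2: Lipschitz approximation.* Let $D_s=\{x'\in\mathbb R^d:|x'|<s\}$. For $A\subset D_{1/4}$, let $J_m(A)$ be the part of $J_{u_m}$ in $A\times(-\frac14,\frac14)$, and put $\sigma_m(A)=\int_{J_m(A)}e_\nu$. Slicing by vertical lines gives $\int_{J_m(A)}[f]\mu_n=|A|$. Hence
$$\mathcal H^d(J_m(A))=|A|+\sigma_m(A),\qquad\sigma_m(D_{1/4})\le\varepsilon_m. \tag{5.6}$$
Define
$$\tilde g_m(x')=\int_{-1/4}^{1/4}\big(\tfrac12-f(u_m(x',x_n))\big)\,dx_n.$$
Then $|\tilde g_m|\le\eta_m$ and $|D\tilde g_m|(A)\le|A|+\sigma_m(A)$.

Almost every vertical line contains a jump. By (5.6), outside a set of measure at most $\varepsilon_m$ it contains exactly one. That jump goes from $i$ to $j$, at height $\tilde g_m(x')$.

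The maximal function of $\sigma_m$ is at most $1$ outside a set of measure $C\varepsilon_m$. So the usual maximal function estimate for $BV$ functions gives a set $A_m\subset D:=D_{1/20}$, with $|D\setminus A_m|\le C\varepsilon_m$, on which $\tilde g_m$ is $C$-Lipschitz and over which each line contains exactly one jump. Extend $\tilde g_m|_{A_m}$ to a $C$-Lipschitz function $g_m$ on $D$ with $|g_m|\le\eta_m$. Let $\Gamma_m\subset J_m(D)$ be its graph over $A_m$. Applying (5.6) to $D$ and to $A_m$, we get
$$\mathcal H^d(J_m(D)\setminus\Gamma_m)\le C\varepsilon_m,\qquad\int_D|\nabla g_m|^2\le C\varepsilon_m. \tag{5.7}$$

*Step 3: the linearized equation.* Let $\zeta\in C_c^\infty(D)$. Deform $u_m$ by $(x',x_n)\mapsto(x',x_n+\tau\zeta(x'))$, cut off vertically away from the jump set. By minimality the first variation vanishes:
$$\int_{J_m(D)}\mu_n\,D\varphi_{u_m^-u_m^+}(\mu)\cdot(\nabla\zeta,0)=0.$$
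By (5.7),
$$\Big|\int_DD\varphi_{ij}(-\nabla g_m,1)\cdot(\nabla\zeta,0)\Big|\le C\varepsilon_m\|\nabla\zeta\|_\infty.$$
By Taylor's formula and (5.7) again, the same bound holds for $\int_DD^2\varphi_{ij}(\nu)(\nabla g_m,\nabla\zeta)$.

Let $\bar g_m$ be the mean of $g_m$. Along a subsequence, $(g_m-\bar g_m)/\sqrt{\varepsilon_m}$ converges in $L^2$, and weakly in $H^1$, to a function $g$. This function solves a uniformly elliptic equation with constant coefficients, and $\|g\|_{H^1}\le C$. Its first-order Taylor polynomial $\ell$ at $0$ therefore satisfies $|\nabla\ell|\le C$, and $|g-\ell|\le C\theta^2$ on $D_{10\theta}$.

*Step 4: conclusion.* Let $P_m$ be the graph of $\bar g_m+\sqrt{\varepsilon_m}\,\ell$. On $J_m(D)$, the distance to $P_m$ tends to $0$ uniformly. We use this and (5.7) off $\Gamma_m$, and the $L^2$ convergence on $\Gamma_m$, to get
$$\int_{J_{u_m}\cap B(0,10\theta)}\operatorname{dist}(\cdot,P_m)^2\le C\theta^{d+4}\varepsilon_m+o(\varepsilon_m).$$
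Let $x_m$ be the point of $P_m$ nearest to $0$, so that $x_m\to0$. For $m$ large, Lemma 5.3 applies in $B(x_m,8\theta)$, with the upward normal of $P_m$. It gives
$$\mathcal E_{u_m}(0,\theta)\le C\theta^2\varepsilon_m+o(\varepsilon_m).$$
This is a contradiction if $C\theta^2\le\frac14$. ∎

**Proposition 5.8** ($\varepsilon$-regularity). *There is $\varepsilon_1>0$ with the following property. If $u$ is minimal in $B(0,r)$ and $|B(0,r)\cap\{u\ne h_{ij,\nu}\}|\le\varepsilon_1r^n$, then $B(0,r/16)$ contains no singular point.*

Proof. By Lemmas 5.2 and 5.3, the quantity $r^{-d}\int_{J_u\cap B(0,r/8)}e_\nu$ is as small as we wish when $\varepsilon_1$ is small. So $\mathcal E_u(z,r/16)\le\varepsilon_0$ for all $z\in E_u\cap B(0,r/16)$. By Lemma 5.5, $\mathcal E_u(z,\theta^mr/16)\to0$ at each of these points.

On the interfaces between pairs other than $\{i,j\}$, the integrand is at least $\frac12$ for every choice of normal. These interfaces are rectifiable, so they have density $1$ at almost all of their points. Hence they have measure zero in $B(0,r/16)$. Only the phases $i$ and $j$ are therefore present in this ball, and Theorem 2.5 applies. ∎

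**Lemma 5.9.** *There is $\tau\in(0,1)$ such that, if $u$ is minimal in $B(x,r)$ and $x\in E_u$, then some ball $B(z,\tau r)\subset B(x,r)$ with $z\in E_u$ contains no singular point.*

Proof. Otherwise, take counterexamples $u_m$ with $x=0$, $r=1$ and $\tau=1/m$, converging in $L^1$ to some $u_\infty$. By Lemma 5.2, $u_\infty$ is not constant in $B(0,\frac12)$. So it has a jump point $z_0$ there.

Choose $\rho<\frac12$ such that, in $B(z_0,\rho)$, the partition $u_\infty$ differs from a flat partition through $z_0$ on a set of measure at most $\varepsilon_1\rho^n/2$. For $m$ large, Proposition 5.8 shows that $u_m$ has no singular point in $B(z_0,\rho/16)$. Also $E_{u_m}$ meets $B(z_0,\rho/32)$, because $u_\infty$ is not constant in that ball. So $\tau=\rho/32$ works for $u_m$, a contradiction. ∎

**Proof of Theorem 5.1.** Let $u$ be minimal in $B(x,4R)$, and put $\Sigma=\operatorname{Sing}u\cap B(x,R)$. For $t\le R$, set
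$$a(t)=\mathcal H^d\big(J_u\cap\{\operatorname{dist}(\cdot,\Sigma)<t\}\big).$$
Take a maximal $2t$-separated subset of $\Sigma$, and let $K(t)$ be its cardinality. By Lemma 5.2,
$$cK(t)\,t^d\le a(t)\le CK(t)\,t^d.$$

The balls of radius $t$ around these points are disjoint. Each contains a ball $B(z,\tau t)$ as in Lemma 5.9. The concentric ball $B(z,\tau t/2)$ lies at distance at least $\tau t/2$ from $\Sigma$, and $J_u$ has measure at least $ct^d$ in it. Hence $a(\tau t/2)\le(1-c)\,a(t)$.

Iterating gives $a(t)\le C(t/R)^\alpha R^d$ for some $\alpha>0$. So $\Sigma$ is covered by $K(t)\le C(R/t)^{d-\alpha}$ balls of radius $2t$. This proves Theorem 5.1, and completes the proof of Theorem 1.3. ∎

## 6. Applications

### 6.1 Classification of singularities

By Theorem 1.3, the singularities of minimal partitions cannot in general be classified by a list of cones. We now show that the singular set can have almost the dimension of the interface even when the number of phases is bounded.

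**Proof of Theorem 1.4.** First let $n=2$. Fix $0<r<\frac12$, and put
$$Q=[-1,1]^2,\qquad s_\pm(x)=(\pm\tfrac12,0)+rx.$$
The squares $s_\pm(Q)$ are disjoint and lie in the interior of $Q$. Let $K$ be the attractor of these two maps. It has Hausdorff dimension $\log2/\log(1/r)$, which takes every value in $(0,1)$.

Let $P$ be $Q$ with the interiors of the two small squares removed. Triangulate $P$ using only its $12$ corners as vertices. This gives $14$ triangles.

Let $\mathcal G$ be the set of maps $s_+^{-m}\circ s_{a_1}\circ\dots\circ s_{a_k}$, with $m,k\ge0$ and $a_1,\dots,a_k\in\{+,-\}$. The squares $s_+^{-m}(Q)$ exhaust the plane. So the images of our triangles under $\mathcal G$ triangulate the complement of the closed set $S=\bigcup_ms_+^{-m}(K)$.

We check that this triangulation is admissible. For a corner $z$ of $\gamma(Q)$, with $\gamma\in\mathcal G$, let $r(z)$ be the ratio of $\gamma$. Then $1^\circ$ holds, with at most $28$ cells at a vertex and at most $42$ nonzero gradients. Condition $2^\circ$ holds because $\sum(2r)^k<\infty$.

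For $3^\circ$, define $\lambda$ by
$$8\lambda(1-2r)=\tfrac12\sum_{T\subset P}|\partial T|.$$
On each side of $Q$, $s_+(Q)$ and $s_-(Q)$, let $q_F$ be $\lambda$ times the outer normal of that square. The net flux out of $P$ is then $8\lambda(1-2r)$, which is the sum of the right sides of (3.2) over the $14$ triangles. The adjacency graph of the triangles is connected, so we can choose $q_F$ on the interior edges such that (3.2) holds in $P$. Finally, put $q_{\gamma(F)}=q_F$ for $\gamma\in\mathcal G$. This is consistent on the sides of the squares, and (3.2) is invariant under homotheties. The family $q_F$ takes at most $27$ values.

The number of colours in Section 3 is therefore bounded independently of $r$. So is the number of phases. Proposition 4.4 gives a minimal partition $u$. Its singular set is the closure of the set of vertices, which is the union of $S$ and a countable set.

For $n>2$, take $u(x_1,x_2)$, and extend the vectors $y_k$ and the rows of $G_k$ by zeros. The conclusions of Lemma 3.7 remain true. They are all that the proof of Lemma 4.1 uses, so that lemma and Proposition 4.4 hold in $\mathbb R^n$. The singular set is the product of the planar one with $\mathbb R^{n-2}$, and it has Hausdorff dimension $n-2+\log2/\log(1/r)$. ∎

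### 6.2 Bernstein type problem

The usual first step towards a Bernstein theorem is to show that the blow-in limits of an entire minimizer, obtained by letting $r\to\infty$ in (1.1), are cones [19, Section 5.2]. For elliptic tensions this step fails in every dimension.

**Corollary 6.1.** *For each $n\ge2$, some elliptic system has a minimal partition of $\mathbb R^n$ none of whose blow-in limits is a cone.*

Proof. Apply the construction to $S=\{0\}$. The argument at the end of Section 4 is valid for any sequence of radii $r_m$. ∎

### 6.3 Proportional tensions

Theorem 5.1 applies to the weighted energies $\varphi_{ij}=\sigma_{ij}\varphi$ described after Lemma 2.4. For these, it improves the statement $\mathcal H^{n-1}(\operatorname{Sing}u)=0$ to a dimension bound strictly below $n-1$.

Our examples do not belong to this class, since each pair of neighboring phases has its own preferred normal $\nu_{kl}$. We do not know whether the singular set can have dimension larger than $n-2$ when all tensions are multiples of one non-Euclidean norm. The usual monotonicity formula is not available there either [6].
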